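\documentclass{elsarticle}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\bB{\mathbb{B}}\def\bD{\mathbb{D}}\def\bI{\mathbb{I}}\def\bv{\boldsymbol{v}}
\def\cA{\mathcal{A}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}\def\cS{\mathcal{S}}\def\cV{\mathcal{V}}\def\cX{\mathcal{X}}\def\cZ{\mathcal{Z}}
\def\eps{\varepsilon}\def\jx{\langle x\rangle}\def\ii{\mathrm{i}}
\DeclareMathOperator{\diver}{div}

\begin{document}
\begin{frontmatter}
\title{On finite-time singularities in three-dimensional flows of viscoelastic fluids of Giesekus type}
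\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Giesekus model without stress diffusion has global weak solutions for large data, also when heat conduction is included. This theory rests on the quadratic relaxation term. It leaves open whether that term also keeps regular solutions regular.

We show that in three dimensions it does not. For all values of the material constants and every integer $m$, we construct periodic initial data of class $C^m$, with positive definite elastic tensor, whose solution develops an isolated singularity in finite time. No external force is used. The elastic stress and the velocity gradient become unbounded, while the velocity and the temperature stay bounded.

The proof is based on a steady linear flow in which elastic waves first grow at an arbitrarily large rate and later decay. The growth allows the waves to be hidden in regular data. The strain they generate can be prescribed, and is used to sustain a stronger copy of the flow at every smaller scale.
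\end{abstract}
\end{frontmatter}

\section{Introduction}

The purpose of this paper is to decide whether regular three-dimensional flows of an incompressible Giesekus fluid remain regular. Let $\Omega$ be the flat three-dimensional torus and $Q_T:=(0,T)\times\Omega$. We consider in $Q_T$ the system
\begin{align}
\diver\bv&=0,\label{s1}\\
\rho(\partial_t\bv+\bv\cdot\nabla\bv)&=\diver\mathbb{T},\label{s2}\\
\partial_t\bB+\bv\cdot\nabla\bB-\nabla\bv\,\bB-\bB(\nabla\bv)^T&=-\mathbb{H},\label{s3}\\
\rho(\partial_te+\bv\cdot\nabla e)+\diver\boldsymbol{q}&=\mathbb{T}:\bD.\label{s4}
\end{align}
The unknowns are the velocity $\bv$, with symmetric gradient $\bD$, the pressure $p$, the symmetric positive definite elastic tensor $\bB$ and the temperature $\theta$. The Cauchy stress, the relaxation term, the heat flux and the internal energy are
\begin{equation}\label{const}
\begin{aligned}
\mathbb{T}&=-p\bI+2\nu\bD+2\rho g\bB,&\qquad \mathbb{H}&=\tau(\bB^2-\bB)+\alpha(\bB-\bI),\\
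\boldsymbol{q}&=-\kappa\nabla\theta,& e&=c_v\theta+g(\operatorname{tr}\bB-3-\ln\det\bB).
\end{aligned}
\end{equation}
We prescribe $(\bv,\bB,\theta)$ at $t=0$, and we assume that the material parameters are constants with
\begin{equation}\label{par}
\rho,\ \nu,\ g,\ \tau,\ \kappa,\ c_v>0,\qquad\alpha\ge0.
\end{equation}
This is the system of Bul\'{\i}\v{c}ek, Los and Wo\'{z}nicki \cite{BLW} with constant coefficients and zero body force. It contains the model of Giesekus \cite{Gi} for every mobility parameter in $(0,1]$. Our result reads as follows.

\begin{thm*}
Assume \eqref{par}. For every $m$ there are initial data of class $C^m$, with $\bB_0$ positive definite and $\theta_0>0$, for which the classical solution of \eqref{s1}--\eqref{const} blows up in finite time.
\end{thm*}

The precise statement, with the rate of the singularity, is Theorem~\ref{THM2} in Section~\ref{Sec3}. Its main ingredient is Theorem~\ref{THM1} in Section~\ref{Sec2}. In the rest of the introduction we fix the notion of solution, explain the mechanism and discuss earlier work.

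\subsection{Thermodynamical background and the notion of the solution}\label{thermo}

Write $D_t:=\partial_t+\bv\cdot\nabla$. We take the scalar product of \eqref{s3} with $\rho g(\bI-\bB^{-1})$ and subtract it from \eqref{s4}. This gives
\begin{equation}\label{temp}
\rho c_vD_t\theta-\kappa\Delta\theta=2\nu|\bD|^2+\rho g\tau|\bB-\bI|^2+\rho g\alpha|\bB^{\frac12}-\bB^{-\frac12}|^2 .
\end{equation}
The right-hand side is the mechanical dissipation and is nonnegative. Once \eqref{s1}--\eqref{s3} are solved, \eqref{temp} is a linear equation, and it has a positive solution for every smooth $\theta_0>0$.

By a classical solution on $[0,T)$ we mean a solution with $\bv\in C([0,T);C^3)$ and $\bB\in C([0,T);C^2)$. An $L^2$ estimate of the difference shows that it is determined by its initial data. Equation \eqref{s3} preserves positive definiteness along trajectories.

\subsection{Reformulation of the rate-type model}

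Put $v:=\bv$ and $B:=(2\rho g/\nu)\bB$. After rescaling the pressure, \eqref{s1}--\eqref{s3} become
\begin{align}
\mathrm{Re}\,D_tv-\Delta v+\nabla p&=\diver B,\qquad\diver v=0,\label{mom}\\
D_tB&=\cF(\nabla v,B)+c_1B+c_2I,\qquad \cF(G,B):=GB+BG^T-\mu B^2,\label{gie}
\end{align}
with $\mathrm{Re}=\rho/\nu$, $\mu=\tau\nu/(2\rho g)>0$, $c_1=\tau-\alpha$ and $c_2=2\rho g\alpha/\nu$.

Let $\cS B$ be the solution of \eqref{mom} with $\mathrm{Re}=0$ and zero mean. Then $\nabla\cS B=\cO B$, where $\cO$ is the Fourier multiplier with symbol
$$
\cO(\xi)\beta=-\big((I-n\otimes n)\beta n\big)\otimes n,\qquad n=\xi/|\xi| .
$$
We denote the partial derivatives of $\cF$ by $\cF_G$ and $\cF_B$, and we set
$$
\cM[G,B]:=\cF_B(G,B)+\cF_G(B)\,\cO .
$$

Let $A$ be a trace-free matrix with $Ae_1=ae_1$, $a>0$. Then
$$
\bar B:=\frac{2a}{\mu}\,e_1\otimes e_1\qquad\text{satisfies}\qquad\cF(A,\bar B)=0 .
$$
Hence $(\omega Ax,\omega\bar B)$ is a steady state of the leading part of the system for every constant $\omega>0$. Our solution is close to such a state with $\omega\approx|x|^{-\eps}$, smoothed in a core that shrinks to a point. To make the strain grow towards the origin, every scale carries a stress perturbation of relative size $\eps$.

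The relaxation erases such perturbations, so they must be supplied continually. They are supplied by plane waves $\beta(t)e^{\ii x\cdot\xi(t)}$ of the linearised system, which obey
\begin{equation}\label{kelvin}
\dot\xi=-A^T\xi,\qquad\dot\beta=\cM(\xi)\beta,\qquad\cM(\xi):=\cM[A,\bar B](\xi).
\end{equation}
We shall choose $A$ so that these waves grow much faster than the flow changes their wavelength, until $\xi$ turns and they decay. A wave that is needed late therefore costs very little in the $C^m$ norm of the data.

\subsection{Novelty and bibliographical remarks}

A route to global weak solutions of the Giesekus model was described by Masmoudi \cite{Ma}. Complete proofs were given in \cite{BLLM} for planar flows and in \cite{BLM} in three dimensions, and heat conduction was included in \cite{BLW}. These works do not address regularity. Regular solutions of rate-type models are known to exist for short times or small data \cite{GS,CM}, and globally for parallel shear flows \cite{Re}. For general large data there are continuation criteria, see \cite{CM,LMZ} for the Oldroyd models.

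Singularities have been constructed for other incompressible models. Elgindi \cite{El} and C\'ordoba, Mart\'{\i}nez-Zoroa and Zheng \cite{CMZ} treated $C^{1,\alpha}$ solutions of the Euler equations. C\'ordoba and Mart\'{\i}nez-Zoroa \cite{CMa} treated the porous media equation with a smooth source. Recent preprints obtain blow-up from smooth data for the unforced Euler and porous media equations \cite{OA,Zh,Da}, and for the Navier--Stokes equations with a smooth force \cite{OA2}. These results concern equations without a viscous term, or they use a force.

We know of no published construction of a singularity for the viscous Giesekus system. The one given here needs no force, no boundary and no restriction on the constants. It is driven by the elastic stress, and inertia is only a perturbation. Since $\eps$ is arbitrarily small, it also shows that bounds on $\nabla\bv$ and $\bB$ in $L^\infty(0,T;L^r(\Omega))$ do not imply regularity for any finite $r$.

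Several ideas are borrowed. The small exponent $\eps$, which makes the linear part of a nonlocal velocity dominant, comes from \cite{El}. Amplifying very small perturbations by the flow at larger scales is the principle of \cite{CMa}. Plane waves on linear flows are classical, see \cite{LPL} for viscoelastic fluids, and solving the unstable components backward in time is the Lyapunov--Perron method. The new points are the flow in Lemma~\ref{choice}, the controllability statement in Lemma~\ref{span}, and their use to sustain a singular flow against relaxation.

The result has limits. The data depend on $m$, and we do not obtain $C^\infty$ data. We make no claim about stability of the singularity, planar flows, or temperature-dependent coefficients.

\subsection{Notation, structure of the paper, and auxiliary tools}

We write vectors as $d=(d_1,d')$ with $d'\in\R^2$, and we put
$$
P:=I-e_1\otimes e_1,\qquad\cV:=\{e_1\otimes d+d\otimes e_1:\ d\in\R^3\}.
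$$
Elements of $\cV$ are identified with the vectors $d$. The Helmholtz projections are $\cQ:=\nabla\Delta^{-1}\diver$ and $\cP:=I-\cQ$. A \emph{singular integral} is a Fourier multiplier whose symbol is smooth away from the origin and homogeneous of degree zero. Near the origin, its kernels on $\Omega$ and on $\R^3$ differ by a smooth function.

Section~\ref{Sec2} contains the linear theory and Section~\ref{Sec3} the construction of the solution. We use the following classical facts.

\begin{prop}[see \cite{St,CRW,Ca}]\label{harm}
Let $3\le q\le4$. A symbol with $|\xi^\alpha\partial_\xi^\alpha\mathsf m|\le M$ for $\alpha\in\{0,1\}^3$ defines a multiplier of norm at most $CM$ on $L^q(\R^3)$. Every singular integral $\cR$ satisfies
$$
\|[\cR,\phi]u\|_q\le C\|\phi\|_{BMO}\|u\|_q,\qquad\|[\cR,\phi]\nabla u\|_q\le C\|\nabla\phi\|_\infty\|u\|_q .
$$
\end{prop}

\begin{prop}[Wiener's theorem]\label{wiener}
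Let $\mathcal J\subset L^1(\R;\mathbb C^N)$ be a closed translation invariant subspace. If $\{\hat k(\varpi):k\in\mathcal J\}=\mathbb C^N$ for every $\varpi\in\R$, then $\mathcal J$ is the whole space.
\end{prop}
\begin{proof}
For $N=1$ see \cite{Ru}. In general, $\mathcal J$ is stable under convolution with $L^1(\R)$. For each $\varpi$, Cramer's rule gives a scalar function $\phi$ with $\hat\phi(\varpi)\ne0$ and $\phi z\in\mathcal J$ for all $z\in\mathbb C^N$. Now apply the scalar case.
\end{proof}

\begin{prop}[Roughness of dichotomies, see \cite{Co}]\label{rough}
Let $M(t)$ be bounded on $(-\infty,0]$ and converge at $-\infty$ to a matrix with no eigenvalue of real part $\sigma$. The values at $t=0$ of the solutions of $\dot z=Mz$ that are $O(e^{\sigma t})$ form a space $\cE$. Its dimension is the number of eigenvalues with real part above $\sigma$.

If $M$ is slightly perturbed in $L^\infty$, then for each $z_0\in\cE$ exactly one $O(e^{\sigma t})$ solution has a value at $t=0$ whose orthogonal projection on $\cE$ is $z_0$. It depends analytically on the perturbation, in the norm $\sup e^{-\sigma t}|z|$. It converges pointwise when the perturbations converge boundedly and pointwise.
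\end{prop}

\section{Linear flows and a priori estimates}\label{Sec2}

In this section we construct the matrix $A$ and solve the linearised equations, first with constant and then with slowly varying coefficients. Let $U(t,\xi)$ be the solution operator of \eqref{kelvin} with $\xi(0)=\xi$. We fix
$$
\lambda_2:=2,\qquad\lambda_3:=\sqrt5,\qquad a:=\lambda_2+\lambda_3 .
$$
A \emph{$\delta$-history} is a measurable function $h=(G,B)$ of $t\in\R$, with $G$ trace-free and $B$ symmetric, such that $|h-(A,\bar B)|\le\delta$ on $\R$ and $h=(A,\bar B)$ for $t<0$.

\begin{thm}\label{THM1}
Let $\mu>0$ and $\sigma\ge100$. There is a matrix $A$ with eigenvalues $a,-\lambda_2,-\lambda_3$ and $Ae_1=ae_1$, for which the following holds uniformly in $3\le q\le4$.

\emph{(i)} There is a singular integral $\Pi$, with even real symbol and range in $\cV$, such that the multiplier norms on $L^q(\R^3)$ satisfy
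$$
\|U(t,\cdot)(I-\Pi)\|\le Ce^{-7t/2}\quad(t\ge0),\qquad\|U(t,\cdot)\Pi\|\le Ce^{\sigma t}\quad(t\le0).
$$

\emph{(ii)} Let $\eta>0$ and let $\delta>0$ be small enough, depending on $\eta$. There are $n_1$ and a bounded subset $\mathcal B$ of the Schwartz space with the following property. To every $\delta$-history $h$ one can assign symmetric fields $\beta_{t'}(t,x)$, $t'\in\R$, which are even in $x$, Lipschitz in $t$ and zero for $|t-t'|\ge n_1$. The fields $\beta_{t'}(t)$, $\cO\beta_{t'}(t)$ and
$$
R_{t'}:=\partial_t\beta_{t'}+G(t)x\cdot\nabla\beta_{t'}-\cM[h(t)]\beta_{t'}
$$
belong to $\mathcal B$. Moreover, $\beta_{t'}(0,x)\in\cV$, and for all $t$
\begin{gather}
\int_\R e^{3(t'-t)_+}\big\|(1+|x|)^{\frac14}\nabla R_{t'}(t)\big\|_q\,dt'\le\eta\delta,\label{res}\\
\Big|\int_\R\cO\beta_{t'}(t,0)\,dt'-A\Big|+\Big|\int_\R\beta_{t'}(0,0)\,dt'-\bar B\Big|\le\eta\delta.\label{resp}
\end{gather}
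The assignment is continuous with respect to pointwise convergence of histories.
\end{thm}

The essential feature of \eqref{resp} is that the error $\eta\delta$ is smaller than the error $\delta$ of the history.

\subsection{Choice of the linear flow}

For $c>0$ and $\Gamma\ge0$, and with $\mathbf 1:=(1,1)$, let
$$
A:=\begin{pmatrix}a&c^{-1}\mathbf 1^T(a-S)\\0&S\end{pmatrix},\qquad S:=\begin{pmatrix}-\lambda_2&0\\-\Gamma&-\lambda_3\end{pmatrix}.
$$
The eigenvectors of $A^T$ for $a,-\lambda_2,-\lambda_3$ are
$$
k_1=(c,1,1),\qquad k_2=(0,1,0),\qquad k_3=(0,\Gamma/(\lambda_3-\lambda_2),1).
$$
We write $\xi=\sum\xi^ik_i$. For the motion of the direction of $\xi$, the line of $k_1$ is a source, that of $k_2$ a saddle, and that of $k_3$ a sink. In the chart $\xi=Xk_1+k_2+Yk_3$ this motion is
$$
\dot X=-a_1X,\qquad\dot Y=a_2Y,\qquad a_1:=a+\lambda_2,\quad a_2:=\lambda_3-\lambda_2 .
$$

The operator $\cA:=\cF_B(A,\bar B)$ is $\beta\mapsto\tilde A\beta+\beta\tilde A^T$, where $\tilde A:=A-2a\,e_1\otimes e_1$ has eigenvalues $-a,-\lambda_2,-\lambda_3$. Thus $\cA$ is diagonalisable, with real eigenvalues at most $-4$. The difference $\cM(\xi)-\cA$ is $O(|n\cdot e_1|)$ and has range in $\cV$. The space $\cV$ is invariant, and on it \eqref{kelvin} reads
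\begin{equation}\label{deq}
\dot d=(\tilde A-a)d-\frac{2a}\mu(n\cdot e_1)(I-n\otimes n)\big[(d\cdot n)e_1+(n\cdot e_1)d\big].
\end{equation}

The matrix $\tilde A-a$ has eigenvectors $d^1=e_1$, $d^2$, $d^3$ with eigenvalues $-b_j$, where
$$
b_1=2a,\qquad b_2=a_1,\qquad b_3=a_1+a_2 .
$$
We normalise them by $d^i\cdot k_j=\delta_{ij}$ for $i,j\in\{2,3\}$. On the orbit starting from $(X,Y)=(1,Y)$, the last term of \eqref{deq} is $O(e^{-a_1t}|d|)$. Hence $|d(t)|\le Ce^{-a_1t}$ for $t\ge0$. Since $b_3<2a_1$, it follows that
\begin{equation}\label{asym}
k_j\cdot d(t)=\Psi_j(Y,d(0))\,e^{-b_jt}+O(e^{-2a_1t}),\qquad j=2,3,
\end{equation}
where $\Psi_j$ is linear in $d(0)$ and continuous in $Y$.

\begin{lem}\label{choice}
One can choose $c$ and $\Gamma$ so that the following holds.

\emph{(a)} The operator $\cM(k_1)$ has two non-real eigenvalues with real part above $\sigma+2$. Its other eigenvalues are real and at most $-4$.

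\emph{(b)} For $\xi^1\ne0$ let $\cE(\xi)\subset\cV$ be the plane of initial values for which the solution of \eqref{kelvin} decays as $t\to-\infty$. Then $(\Psi_2,\Psi_3)(0,\cdot)$ maps $\cE(k_1+k_2)$ onto $\R^2$.
\end{lem}

\begin{proof}
On the quotient by $\cV$, the operator $\cM$ acts as $\cA$. It is therefore enough to study \eqref{deq}. At $\xi=k_1$ write $d=ye_1+z$ with $z\perp k_1$, and put $\nu_0:=2ac^2/(\mu(2+c^2))$. Then
$$
\dot y=-2a\big(y-c^{-1}\mathbf 1\cdot z'\big),\qquad\dot z'=(S-a-\nu_0)z'+\frac{2c\nu_0}{2+c^2}\,y\,\mathbf 1 .
$$
With $\zeta':=\zeta+a+\nu_0$, the eigenvalues $\zeta$ are the roots of
$$
(\zeta+2a)(\zeta'+\lambda_2)(\zeta'+\lambda_3)+\frac{4a\nu_0}{2+c^2}\,(\Gamma-2\zeta'-a)=0 .
$$
For $\Gamma=0$ and small $c$ they are real and close to $-b_1<-b_3<-b_2$. Increasing $\Gamma$ adds a positive constant to the cubic and does not change the sum of the roots. The smallest root therefore decreases and stays strictly to the left of the other two. As $\Gamma\to\infty$, the roots are asymptotic to the cube roots of a negative multiple of $\Gamma$. This proves (a) for all large $\Gamma$.

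The orbit through $k_1+k_2$ does not depend on $\Gamma$. For every $\Gamma\ge0$, Proposition~\ref{rough} gives a plane $\cE_\Gamma$ associated with the two roots on the right. For large $\Gamma$ it equals $\cE(k_1+k_2)$. Both $\cE_\Gamma$ and $\Psi_j$ are analytic in $\Gamma$. So $(\Psi_2,\Psi_3)(0,\cdot)$ is bijective on $\cE_\Gamma$ outside a discrete set of $\Gamma$, provided it is bijective for $\Gamma=0$.

Let $\Gamma=0$ and use the variables $(cd_1,d')$. In them $\tilde A-a$ does not depend on $c$. On our orbit $|n\cdot e_1|\le c\min(1,X)$, and the last term of \eqref{deq} has a matrix of size $O(c^2\min(1,X))$. As $c\to0$, the plane $\cE_0$ thus tends to the span of $d^2,d^3$, and $\Psi_j(0,d)$ tends to $k_j\cdot d$. The map is therefore bijective for small $c$. We fix such a $c$, and then a large $\Gamma$ outside the discrete set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM1}\,(i)]
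In a small backward invariant cone $\mathcal N=\{|(\xi^2,\xi^3)|<r_0|\xi^1|\}$ the bundle $\cE$ has an analytic invariant complement. Indeed, seek it as a graph given by a power series in $(\xi^2/\xi^1,\xi^3/\xi^1)$. The divisors are
$$
j_2(a+\lambda_2)+j_3(a+\lambda_3)-\zeta_u+\zeta_s,
$$
where $\zeta_u$ is a non-real and $\zeta_s$ a real eigenvalue of $\cM(k_1)$. They never vanish and grow linearly in $j_2+j_3$. Hence the series converges by the method of majorants.

Let $\Pi$ be the projection on $\cE$ along this complement, multiplied by an even homogeneous cut-off that is supported in $\mathcal N$ and equals one near $\pm k_1$. For small $r_0$, solutions in $\cE$ are $O(e^{(\sigma+1)t})$ backward in time. Solutions in the complement decay at a rate at least $15/4$ while $\xi(t)\in\mathcal N$.

After an orbit has left a fixed cone around $k_1$, the integral of $|n\cdot e_1|$ along it is bounded uniformly. From then on all solutions decay like $e^{-4t}$. This gives the bounds in (i) pointwise in $\xi$, with slightly better rates.

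The fields $\xi^i\partial_{\xi^i}$ commute with the flow of $\xi$. Applied to the coefficients along an orbit, they give functions bounded uniformly in time. By Duhamel's formula, used in each invariant block while $\xi(t)\in\mathcal N$, each such derivative costs at most a factor $C(1+|t|)$. We conclude by Proposition~\ref{harm} in the coordinates $\xi^i$.
\end{proof}

\subsection{The strain generated by decaying waves}

A \emph{packet} is a real, even, smooth function $b(\xi)\in\cE(\xi)$ with compact support in $\{\xi^1\xi^2\xi^3\ne0\}$. Its \emph{response}
$$
\mathsf k_b(t):=\int\cO(\xi(t))\,U(t,\xi)\,b(\xi)\,d\xi
$$
is the velocity gradient that the corresponding superposition of waves produces at the origin. It is trace-free and decays exponentially as $|t|\to\infty$.

\begin{lem}\label{span}
The responses are dense in the space of integrable functions on $\R$ with values in the trace-free matrices.
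\end{lem}

\begin{proof}
The responses form a translation invariant linear space. By Proposition~\ref{wiener} it suffices to prove the following. Let $\varpi\in\R$ and $\Lambda\in\mathbb C^{3\times3}$, and suppose that
\begin{equation}\label{ann}
\int_\R e^{-\ii\varpi t}F(\xi(t))d(t)\,dt=0,\qquad F(\xi)d:=\Lambda:\cO(\xi)(e_1\otimes d+d\otimes e_1),
\end{equation}
whenever $\xi^1\xi^2\xi^3\ne0$ and $d(0)\in\cE(\xi)$. Then $\Lambda$ is a multiple of $I$.

After subtracting such a multiple we have $\Lambda=\begin{pmatrix}0&\mathsf p^T\\\mathsf q&\mathsf M\end{pmatrix}$, and we assume that $\Lambda\ne0$. With $\xi_1=\xi\cdot e_1=cX$,
$$
Fd=-\frac{(d\cdot\xi)\,e_1\cdot\Lambda\xi+\xi_1\,d\cdot\Lambda\xi}{|\xi|^2}+2\,\frac{\xi_1(d\cdot\xi)\,\xi\cdot\Lambda\xi}{|\xi|^4}.
$$
Put $k:=(k_2+Yk_3)'\in\R^2$. Then $F=(cX)^lF_l(Y)+O(X^{l+1})$, where
$$
\begin{aligned}
l&=0,&F_0d&=-\frac{(d'\cdot k)(\mathsf p\cdot k)}{|k|^2}&&\text{if }\mathsf p\ne0,\\
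l&=1,&F_1d&=-\frac{d'\cdot\mathsf Mk}{|k|^2}+2\frac{(d'\cdot k)(k\cdot\mathsf Mk)}{|k|^4}&&\text{if }\mathsf p=0,\ \mathsf M\ne0,\\
l&=2,&F_2d&=-\frac{d'\cdot\mathsf q}{|k|^2}+2\frac{(d'\cdot k)(k\cdot\mathsf q)}{|k|^4}&&\text{if }\mathsf p=0,\ \mathsf M=0,\ \mathsf q\ne0 .
\end{aligned}
$$
In each case $F_ld^1=0$. We examine \eqref{ann} on orbits that pass close to the saddle.

\emph{Removing the Taylor part.} Fix $N>4a_1/a_2$ and a cut-off $\chi$ equal to one near $0$. There is a covector $\phi=X^l\chi(Y)\sum_{i<N}\phi_i(X)Y^i$ such that
$$
\tilde F:=F+(-a_1X\partial_X+a_2Y\partial_Y-\ii\varpi)\phi+\phi\cM
$$
is $O(X^l|Y|^N)$ for $0\le X\le1$. Indeed, the $\phi_i$ solve successive linear equations with a regular singular point at $X=0$. These have analytic solutions, because the irrationality of $\sqrt5$ gives $ia_2\ne b_j+i'a_1$ for all integers $i,i'\ge0$.

At the order $X^l$ the recursion is diagonal in the basis $d^j$. Hence
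$$
\tilde F=(cX)^l\tilde F_l(Y)+O\big(X^{l+1}\min(1,|Y|^N)\big),\qquad\tilde F_ld^1=0 .
$$
Start the orbit at $(1,Y)$, and let $d(0)$ be a smooth section of $\cE$ near $Y=0$. Along the orbit, $e^{-\ii\varpi t}(\tilde F-F)d$ is the time derivative of $e^{-\ii\varpi t}\phi d$. So \eqref{ann} gives, for $Y\ne0$,
$$
J(Y):=\int_0^\infty e^{-\ii\varpi t}\tilde Fd\,dt=-\phi(1,Y)d(0)-\int_{-\infty}^0e^{-\ii\varpi t}Fd\,dt .
$$
The backward orbits converge to the source, with bounded derivatives in $Y$. By Proposition~\ref{rough}, $J$ extends smoothly across $Y=0$.

On the other hand, \eqref{asym} and the substitution $u=|Y|e^{a_2t}$ give, as $Y\to0^\pm$,
$$
J(Y)=\frac{c^l}{a_2}\sum_{j=2,3}\Psi_j(Y,d(0))\,I_j^\pm\,|Y|^{s_j}+O\big(|Y|^{(l+2)a_1/a_2}\big),
$$
where
$$
s_j:=\frac{\ii\varpi+la_1+b_j}{a_2},\qquad I_j^\pm:=\int_0^\infty\tilde F_l(\pm u)d^j\,u^{-s_j-1}\,du .
$$
We have $s_3=s_2+1$. The real parts of $s_2$ and $s_3$ are irrational and smaller than $(l+2)a_1/a_2$. A smooth function cannot have such a power as its leading term. By Lemma~\ref{choice}\,(b) we can choose the section with $\Psi_2\ne0$ at $Y=0$, which gives $I_2^\pm=0$. We then choose it with $\Psi_3\ne0$, which gives $I_3^\pm=0$.

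\emph{Residues.} The numbers $I_j^\pm$ are the finite parts of the same integrals with $F_l$ in place of $\tilde F_l$, because the integrands differ by an exact derivative. The rational function $F_l$ is bounded at infinity. Its only possible poles are the two non-real roots $Y_\pm$ of $k\cdot k=0$.

Let $r_\pm$ be the residues of $Y^{-s_j-1}F_l(Y)d^j$ at these points, for the principal branch. Keyhole contours around the two half-axes give $r_++r_-=0$ and $r_++e^{-2\pi\ii s_j}r_-=0$. Since $s_j\notin\mathbb Z$, both residues vanish. Thus
\begin{equation}\label{residue}
\operatorname{Res}_{Y_\pm}\,Y^{-s_2-1}F_l(Y)d=0\qquad\text{for }d=d^2\text{ and for }d=d^*:=d^2-d^3/Y .
\end{equation}
Here $(d^2)'\cdot k=1$ and $(d^*)'\cdot k=0$ for all $Y$. The null vectors $k_\pm:=k(Y_\pm)$ form a basis of $\mathbb C^2$, and $(d^*)'(Y_\pm)$ is a nonzero multiple of $k_\pm$.

If $l=0$, then \eqref{residue} with $d^2$ gives $\mathsf p\cdot k_\pm=0$, so $\mathsf p=0$. If $l=2$, then \eqref{residue} with $d^*$ gives $\mathsf q\cdot k_\pm=0$, so $\mathsf q=0$. If $l=1$, the choice $d^*$ gives $k_\pm\cdot\mathsf Mk_\pm=0$. Hence $\mathsf M=m_1I+m_2\mathsf J$, where $\mathsf J$ is the rotation by a right angle. Then
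$$
F_1d^2=\frac{m_1-m_2\,(d^2)'\cdot\mathsf Jk}{|k|^2}.
$$
The vectors $k_\pm$ are eigenvectors of $\mathsf J$ for its two eigenvalues $\pm\ii$. So \eqref{residue} gives $m_1\pm\ii m_2=0$, that is, $\mathsf M=0$. Each case is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM1}\,(ii)]
We first adapt a packet $b$ to a $\delta$-history $h=(G,B)$ and a time $t'$. Let $\dot\Phi=G\Phi$, $\Phi(t')=I$, and $\xi(t):=\Phi(t)^{-T}\xi$. On the support of $b$, the unperturbed directions converge uniformly to the source backward in time and to the sink forward in time. Both attract exponentially in the respective time direction. For small $\delta$ the perturbed direction therefore stays within $C_b\delta$ of the unperturbed one for all $t$, and its derivatives in $\xi$ are bounded.

By Proposition~\ref{rough}, the equation $\dot z=\cM[h(t)](\xi(t))z$ has one backward decaying solution whose value at $t'$ projects to $b(\xi)$. Put $\mathsf e(t):=e^{\sigma t}$ for $t\le0$ and $\mathsf e(t):=e^{-7t/2}$ for $t\ge0$. All $\xi$-derivatives of $z$ are $O(\mathsf e(t-t'))$, and $z$ differs from the unperturbed solution by at most $C_b\delta\,\mathsf e(t-t')$. For $t\le0$ the equation is unperturbed and is stable modulo $\cV$, so $z\in\cV$ there.

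The field
$$
\beta^b_{t'}(t,x):=\int z(t,\xi)\,e^{\ii\xi\cdot\Phi(t)^{-1}x}\,d\xi
$$
solves the linearised equation exactly. Both $\beta^b_{t'}$ and $\cO\beta^b_{t'}$ are Schwartz functions of $\Phi^{-1}x$, with seminorms $O(\mathsf e(t-t'))$. Since $\det\Phi=1$ and $\lambda_3+a/4<3.3$, we get for small $\delta$
\begin{equation}\label{tail}
e^{3(t'-t)_+}\big\|(1+|x|)^{\frac14}\nabla\beta^b_{t'}(t)\big\|_q\le C_be^{-|t-t'|/10}.
\end{equation}
Moreover, the function $\cO\beta^b_{t'}(t,0)-\mathsf k_b(t-t')$ and its derivative in $t$ are bounded by $C_b\delta\,\mathsf e(t-t')$.

By Lemma~\ref{span} there is a packet $b_0$ with $\int\mathsf k_{b_0}=A$. The error
$$
u(t):=\int_\R\cO\beta^{b_0}_{t'}(t,0)\,dt'-A
$$
satisfies $|u|+|\dot u|\le C\delta$, with $C$ independent of $\eta$. Write $u=\sum_{i=1}^8u_iE_i$ in a basis of the trace-free matrices. Let $\varphi$ be a probability density supported in $(-\eta',\eta')$. By Lemma~\ref{span}, choose packets $b_i$ with $\|\mathsf k_{b_i}-\varphi E_i\|_1\le\eta'$. Define
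$$
\tilde\beta_{t'}:=\beta^{b_0}_{t'}-\sum_iu_i(t')\,\beta^{b_i}_{t'} .
$$
Then
$$
\Big|\int_\R\cO\tilde\beta_{t'}(t,0)\,dt'-A\Big|\le|u-\varphi*u|+C\eta'\delta+C(\eta')\delta^2\le C\eta'\delta+C(\eta')\delta^2 .
$$

For $t<0$, the bounded function $Z(t):=\int\tilde\beta_{t'}(t,0)\,dt'$ solves
$$
\dot Z=\cA Z+\cF_G(\bar B)\int_\R\cO\tilde\beta_{t'}(t,0)\,dt' .
$$
The operator $\cA$ is stable and $\cA\bar B+\cF_G(\bar B)A=2\cF(A,\bar B)=0$. So $|Z(0)-\bar B|$ obeys the same bound.

We choose $\eta'$ small in terms of $\eta$, and then $\delta$ small. Finally we multiply $\tilde\beta_{t'}$ by a cut-off in $t-t'$ that equals one on $[1-n_1,n_1-1]$ and vanishes outside $(-n_1,n_1)$. By \eqref{tail} and the exponential decay, \eqref{res} and \eqref{resp} hold for large $n_1$. Continuity in $h$ follows from Proposition~\ref{rough}.
\end{proof}

\subsection{A priori estimates for slowly varying coefficients}

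From now on $m\ge3$ is fixed, and $A$ is given by Theorem~\ref{THM1} with $\sigma=40m$. Let $|x|_A$ be the Euclidean norm of the coordinates of $x$ in an eigenbasis of $A$. Outside a neighbourhood of the origin we modify it to a smooth, even, periodic function with values in $(0,\frac12]$. For small $\eps$ and $T$ we define
$$
\ell(t):=(10\eps(T-t))^{1/\eps},\quad\jx:=(|x|_A^2+\ell^2)^{\frac12},\quad\omega:=\jx^{-\eps},\quad\varrho:=\jx\,e^{10(T-t)\omega}.
$$
Note that $\dot\ell=-10\ell^{1-\eps}$, that $1\le\varrho/\jx\le e^{1/\eps}$, and that $|\nabla\ln\varrho|\le C/\jx$.

Let $n_0\ge10$, $\gamma:=1/n_0$ and $q:=3/(1-\gamma)$. We use the norms
$$
\|W\|_{(j)}:=\sup_{0\le t<T}\ \sup_{r>0}\ r^{\gamma+\eps}\,\|\varrho^j\nabla^jW(t)\|_{L^q(\{\jx\ge r\})}.
$$
We write $\|W\|^*_{(j)}$ when the factor $(\omega+1/T)^{-1}$ is inserted in the $L^q$ norm.

\begin{lem}\label{weights}
\emph{(a)} A singular integral $\cR$ is bounded in $\|\cdot\|_{(0)}$ and $\|\cdot\|^*_{(0)}$, uniformly in $n_0,\eps,T$. In these norms and in $L^q$, the difference $\varrho^j\nabla^j\cR W-\cR(\varrho^j\nabla^jW)$ is bounded by $C(\eps)$ times the norms of $\varrho^i\nabla^iW$, $i<j$.

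\emph{(b)} If $G$ has zero mean and $\jx\le\langle y\rangle$, then, with $C=C(n_0)$,
$$
|G(x)-G(y)|\le C\omega(x)\Big(1+\ln\frac{\langle y\rangle}{\jx}\Big)\|\nabla G\|_{(0)},\qquad|G|\le C\eps^{-1}\omega\,\|\nabla G\|_{(0)} .
$$
\end{lem}

\begin{proof}
Decompose into shells $\jx\sim2^{-i}$, the innermost of which is a ball. By the kernel bound, the $L^q$ norm of $\cR$ from one shell to another at distance $d$ is $O(2^{-3d/4})$ inwards and $O(2^{-2d})$ outwards. This gives the boundedness. For the difference in (a), use the last estimate of Proposition~\ref{harm} on neighbouring shells, and move the derivatives to the kernel on distant shells. Part (b) is Morrey's inequality on each shell, summed over the shells.
\end{proof}

Let $v$ be odd and solenoidal and let $B$ be even. Assume that
\begin{equation}\label{H}
|\nabla v-(\omega-1)A|+|B-\omega\bar B|\le\delta_0\omega,\qquad\jx^j\big(|\nabla^{j+1}v|+|\nabla^jB|\big)\le L_j\omega\quad(1\le j\le m).
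\end{equation}
Since $v(t,0)=0$, we have $|v-\omega Ax|\le C((\delta_0+\eps)\omega+1)|x|$ near the origin. A direct computation gives
$$
D_t\ln\varrho=\big(1-(\ell/\jx)^\eps\big)D_t\ln\jx-10\omega .
$$
For small $\delta_0$ and $\eps$ it follows that
\begin{equation}\label{rho}
|D_t\ln\jx|\le C\omega,\qquad-21\omega-C\le D_t\ln\varrho\le-5\omega+C .
\end{equation}

We work with the gradient of \eqref{gie}. Let $W=(W_1,W_2,W_3)$ be a triple of symmetric matrix fields. The operator $\cM$ acts on each $W_k$, while $\cQ$, $\cP$ and $\nabla v$ act on the index $k$. Define $\cL:=D_t+\cZ$, where
$$
\cZ W:=(\nabla v)^T\cQ W-(\nabla v)\cP W+10\,\cP(\omega\cP W)-\cQ\big(\cM[\nabla v,B]+c_1\big)\cQ W .
$$
The terms with $\cP$ only serve to damp the part of $W$ that is not a gradient. The field $v\cdot\nabla\cP W-(\nabla v)\cP W$ is solenoidal. So if $\cL W=f$, then $V:=\cQ W$ solves
\begin{equation}\label{proj}
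\partial_tV+\nabla(v\cdot V)=\cQ\big((\cM[\nabla v,B]+c_1)V+f\big).
\end{equation}

\begin{prop}\label{inverse}
There are $n_0$, $\delta_0$ and $C$ such that the following holds for all small $\eps$ and $T$. Under \eqref{H}, $\cL$ has a linear right inverse $\cG$ that preserves parity and satisfies $(\cG f)_k(0,x)\in\cV$. Moreover,
$$
\|\cG f\|_{(0)}\le C\|f\|^*_{(0)},\qquad\|\cG f\|_{(j)}\le C_j\Big(\|f\|^*_{(j)}+(1+L_j)\sum_{i<j}\|f\|^*_{(i)}\Big)\quad(1\le j\le m).
$$
The constant $C_j$ may depend on $\eps,L_1,\dots,L_{j-1}$, but not on $L_j$ or $T$.
\end{prop}

\begin{proof}
We patch together inverses with frozen coefficients. In this proof $C$ does not depend on $n_0$, and $o(1)$ refers to $\delta_0,\eps,T\to0$ with $n_0$ fixed.

\emph{Frozen coefficients.} Let $\bar\cZ$ be the operator $\cZ$ on $\R^3$ with $(\nabla v,B,\omega,c_1)$ replaced by $(A,\bar B,1,0)$. For a constant $\bar\omega>0$, the equation $\partial_tu+\bar\omega(Ax\cdot\nabla+\bar\cZ)u=f$ is solved by
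\begin{equation}\label{green}
u(t,x)=\int_0^T\big[\mathsf g_sf(t')\big](e^{-sA}x)\,dt',\qquad s=\bar\omega(t-t'),
\end{equation}
where $\mathsf g_s$ is the singular integral
$$
\mathsf g_s=e^{-sA^T}U(s,\cdot)(1_{s>0}-\Pi)\cQ+1_{s>0}\,e^{s(A-10)}\cP .
$$
By Theorem~\ref{THM1}\,(i), its norm on $L^q$ is at most $Ce^{-s}$ for $s>0$ and at most $Ce^{(\sigma-5)s}$ for $s<0$. Hence $\sup_t\|u\|_q\le C(\bar\omega+1/T)^{-1}\sup_t\|f\|_q$. Only the term with $\Pi$ contributes at $t=0$, so $u_k(0,x)\in\cV$.

\emph{Localisation.} Take $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\sum_i\chi(\cdot-i)^2=1$. Put $r_i:=e^{-in_0}$ and $\omega_i:=r_i^{-\eps}$. For $\omega_i\ge T^{-1/2}$ and $l\in\mathbb Z$ let
$$
\chi_{il}:=\chi\big(n_0^{-1}\ln(\jx/r_i)\big)\,\chi\big(\omega_it/n_0-l\big),\qquad\text{and let}\quad\chi_\infty:=\Big(1-\sum\chi_{il}^2\Big)^{\frac12}.
$$
Then $|D_t\chi_{il}|\le C\omega_i/n_0$ and $\|\chi_{il}\|_{BMO}\le C/n_0$.

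Using a slightly larger cut-off, extend $v$ from the support of $\chi_{il}$ to an odd field $v_i$ on $\R^3$ with $|\nabla v_i-\omega_iA|\le o(1)\omega_i$. On the time interval of $\chi_{il}$, let $\psi$ be the inverse flow of $v_i$ followed by the flow of $\omega_iAx$. Then $\psi(t,0)=0$ and $\|\nabla\psi-I\|_\infty=o(1)$.

Apply \eqref{green}, with $\bar\omega=\omega_i$, to $(\chi_{il}f)\circ\psi^{-1}$, and compose the result with $\psi$. Call this field $u_{il}$. Let $u_\infty$ solve $D_tu_\infty=\chi_\infty f$ with zero initial value. We define
$$
\cG_0f:=\chi_\infty u_\infty+\sum\chi_{il}u_{il},\qquad\cK f:=\cL\cG_0f-f .
$$
Since $n_0\gamma=1$, the weight $r^\gamma$ varies by a bounded factor on the support of $\chi_{il}$. Hence $\|u_{il}\|_q\le Ce^i\omega_i\|f\|^*_{(0)}$. Summing a geometric series, we get $\|\cG_0f\|_{(0)}\le C\|f\|^*_{(0)}$.

\emph{The error.} The contribution of $u=u_{il}$ to $\cK f$ is
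\begin{equation}\label{err}
(D_t\chi_{il})u+\omega_i[\bar\cZ,\chi_{il}]u+\omega_i\chi_{il}\big(\bar\cZ u-(\bar\cZ(u\circ\psi^{-1}))\circ\psi\big)+(\cZ-\omega_i\bar\cZ)(\chi_{il}u).
\end{equation}
By Proposition~\ref{harm}, the first two terms have $L^q$ norm at most $Cn_0^{-1}\omega_i\|u\|_q$.

For the third term, note that $\bar\cZ$ is a polynomial in the entries of $\cQ$. A gradient composed with $\psi$ becomes a gradient after multiplication by $(\nabla\psi)^T$. A solenoidal field composed with $\psi$ becomes solenoidal after multiplication by $\operatorname{adj}\nabla\psi$. Thus $\cQ$ commutes with composition by $\psi$ up to an operator of norm $o(1)$, and the third term is $o(1)\omega_i\|u\|_q$.

The fourth term is $o(1)\omega_i\|u\|_q$ as well. This follows from \eqref{H} on a large neighbourhood of the support of $\chi_{il}$, and from the decay of the kernels elsewhere.

The same decay shows that on shells at logarithmic distance $d\ge n_0$ from the support, the whole of \eqref{err} is at most $Ce^{-d/2}\omega_i\|u\|_q$. So these bounds can be summed over $i$. On the support of $\chi_\infty$ we have $\omega\le CT^{-1/2}$, so $u_\infty$ contributes at most $CT^{1/2}\|f\|^*_{(0)}$. Altogether,
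$$
\|\cK f\|^*_{(0)}\le(C/n_0+o(1))\,\|f\|^*_{(0)} .
$$

\emph{Derivatives.} Apply $\varrho^j\nabla^j$ to the formula for $u_{il}$, and move it onto $f$ by the chain rule and Lemma~\ref{weights}\,(a). We call a term \emph{lower order} if it is controlled by $C_j(1+L_j)\sum_{i<j}\|f\|^*_{(i)}$. The commutators are of this kind. So are the terms in which a derivative falls on a cut-off, on $\nabla\psi$ or on a coefficient, since a derivative of order $j$ of $(\nabla v,B)$ occurs at most once in each of them. So is the part of the integrand of \eqref{green} lying away from the transported support of $\chi_{il}f$, because the kernel of $\mathsf g_s$ is smooth there.

What remains is \eqref{green} applied to $\chi_{il}\varrho^j\nabla^jf$, with an extra factor in the integrand. This factor is bounded by
$$
C\Big(|e^{-sA}|\,\frac{\varrho(t,x)}{\varrho(t',x')}\Big)^j,
$$
where $(t,x)$ and $(t',x')$ lie on one trajectory of $v_i$. Along such a trajectory $\omega=(1+o(1))\omega_i$, and \eqref{rho} holds. So the factor is at most $C$ for $s>0$ and at most $Ce^{26j|s|}$ for $s<0$.

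Since $\sigma-5-26m\ge1$, the field $\varrho^j\nabla^ju_{il}$ obeys the same bound as $u_{il}$, with $\|f\|^*_{(j)}$ on the right and up to lower order terms. The same is true of $u_\infty$, for which the flow gradient is $I+O(T^{1/2})$.

Finally, apply $\varrho^j\nabla^j$ to \eqref{err}. Up to lower order terms and factors $1+o(1)$, we obtain the same four operators acting on $\varrho^j\nabla^ju$. Therefore
$$
\|\cK f\|^*_{(j)}\le(C/n_0+o(1))\|f\|^*_{(j)}+C_j(1+L_j)\sum_{i<j}\|f\|^*_{(i)} .
$$
We fix $n_0$, and then $\delta_0$, so that the first factor is at most $\frac12$ for $0\le j\le m$. By induction on $j$, the Neumann series $\cG:=\cG_0(I+\cK)^{-1}$ converges in all these norms and has the stated properties.
\end{proof}

\section{Existence of singular solutions}\label{Sec3}

We now state the main result precisely and prove it.

\begin{thm}\label{THM2}
Assume \eqref{par} and let $m\ge3$. There is $C$ with the following property. For every sufficiently small $\eps>0$ and every $T\in(0,T_0(\eps)]$, the system \eqref{s1}--\eqref{const} has a classical solution on $[0,T)$ with
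$$
\bv\in C([0,T);C^{m+1}(\Omega)),\qquad\bB\in C([0,T);C^m(\Omega)),
$$
and with $\bB$ positive definite everywhere. It satisfies
$$
\frac{C^{-1}}{|x|^\eps+\eps(T-t)}\le|\bB(t,x)|\le\frac{C}{|x|^\eps+\eps(T-t)},\qquad|\nabla\bv|\le C|\bB|,\qquad|\nabla\bv(t,0)|\ge\frac{C^{-1}}{\eps(T-t)} .
$$
The initial temperature is an arbitrary smooth positive function, and $\bv$ and $\theta$ are bounded in $Q_T$.
\end{thm}

The proof is a fixed point argument for \eqref{mom}--\eqref{gie}. The objects $A$, $n_0$ and $\delta_0$ are already fixed, and $C$ may depend on them. The other parameters are chosen in the order
$$
\eta,\qquad\delta,\qquad K_0,\qquad\eps,\qquad K_1,\dots,K_{m+1},\qquad T .
$$
We write $o(1)$ for a quantity that is as small as we wish once $\eps$ is small, depending on $\eta,\delta,K_0$, and $T$ is then small.

\medskip
\noindent\underline{Step 1: the set of approximations.} Put $B_*:=\delta^{3/2}\omega P$. Let $\cX$ be the set of pairs $(\tilde B,w)$ on $[0,T)\times\Omega$ with the following properties. The field $\tilde B$ is symmetric and even, and at every time it has the same mean as $(\omega\bar B+B_*)(0,\cdot)$. The field $w$ is odd and solenoidal. They satisfy
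\begin{gather}
\|\nabla\tilde B\|_{(0)}\le K_0\eps,\qquad\|\nabla\tilde B\|_{(j)}\le K_j\ \ (1\le j\le m),\qquad\sum_{j<m}\|\omega^{-1}\partial_t\nabla\tilde B\|_{(j)}\le K_{m+1},\label{X1}\\
|\cO\tilde B-(\omega-1)A|\le\delta\omega\ \text{ in }Q_T,\qquad|\tilde B-\omega\bar B|\le\delta\omega\ \text{ and }\ P\tilde BP=B_*\ \text{ at }t=0,\label{X2}\\
\sum_{j\le m}\|\nabla^2w\|_{(j)}\le T^{1/4},\qquad\sup_t\|\partial_tw\|_q\le T^{-1}.\label{X3}
\end{gather}
This set is convex. By the Arzel\`a--Ascoli theorem it is compact for locally uniform convergence on $[0,T)\times\Omega$.

Given $(\tilde B,w)\in\cX$, put $v:=\cS\tilde B+w$. Let $B$ solve \eqref{gie} along the trajectories of $v$, with $B(0)=\tilde B(0)$. By \eqref{X2}, the Schur complement of the $(1,1)$ entry of $B(0)/\omega$ is at least $\delta^{3/2}-C\delta^2>0$. So $B(0)$ is positive definite.

By \eqref{X3} and Lemma~\ref{weights}, $|\nabla w|\le\eps\omega$ for small $T$. The difference $Z:=B/\omega-\bar B$ therefore satisfies
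$$
D_tZ=\omega\big(\cA Z+O(|Z|^2+\delta+\eps)\big)+O(1),\qquad|Z(0)|\le\delta,
$$
as long as $|Z|\le1$. Since $\cA$ is stable, we obtain
\begin{equation}\label{close}
|\nabla v-(\omega-1)A|+|B-\omega\bar B|\le C\delta\omega\quad\text{in }Q_T .
\end{equation}

Next we verify the derivative bounds in \eqref{H}, with
\begin{equation}\label{Lj}
L_j\le C(\eps,K_0,\dots,K_{j-1})\,(1+K_j)^{3/q}.
\end{equation}
For $v$ and for $B(0)$ this is the Gagliardo--Nirenberg inequality on each shell. Along trajectories, $\nabla^jB$ solves a linear system with matrix $\omega\cA_j+O(\delta\omega+1)$. Here $\cA_j$ is constant and diagonalisable, with eigenvalues at most $-4+j\sqrt5$. By induction on $j$, the source is bounded by $\omega^2\varrho^{-j}$ times a constant of the form \eqref{Lj}. By \eqref{rho}, the quantity $\omega^{-1}\varrho^j\nabla^jB$ is damped at a rate at least $\omega-C$. This proves \eqref{Lj} for $B$. Hence Proposition~\ref{inverse} applies to $(v,B)$.

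We also need the coefficients to be almost constant at each scale. Fix $N$, and suppose that $r\ge\ell(t)/N$ and $N^{-1}\le|x|/r\le N$. We claim that
\begin{equation}\label{osc}
|\nabla v(t,x)-\nabla v(t,re_1)|+|B(t,x)-B(t,re_1)|\le o(1)\,r^{-\eps}.
\end{equation}
For $\nabla v$, and for $B$ at $t=0$, this follows from \eqref{X1}, \eqref{X3} and Lemma~\ref{weights}\,(b). For $B$ at later times, follow the two trajectories backward for the time $nr^\eps$, or until $t=0$. Their velocity gradients differ by at most $C(n,N)K_0\eps r^{-\eps}$, and any earlier difference in $B$ is damped by the factor $Ce^{-n}$. The claim follows by taking $n$ large and then $\eps$ small.

\medskip
\noindent\underline{Step 2: superposition of waves over the scales.} For $r<\ell(0)$ define $t_r$ by $\ell(t_r)=r$. For $r\ge\ell(0)$ put $t_r:=-\infty$. In the local time $s=r^{-\eps}t$ define
$$
h_r(s):=r^\eps(\nabla v,B)(t,re_1)\qquad\text{if }r^\eps\le\delta,\quad0\le t<T\quad\text{and}\quad t\ge t_r-n_1r^\eps .
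$$
Otherwise put $h_r(s):=(A,\bar B)$. By \eqref{close}, $h_r$ is a $C\delta$-history for small $\eps$, with $C$ independent of $\eta$ and $n_1$. Let $n_1$ and $\beta^r_{s'}$ be given by Theorem~\ref{THM1}\,(ii), with $C\delta$ in place of $\delta$. We define $B^0$ as the periodisation of
$$
\int_0^1\eps r^{-\eps}\int_{r^{-\eps}t_r}^\infty\beta^r_{s'}(r^{-\eps}t,x/r)\,ds'\,\frac{dr}r .
$$

For $r<\ell(0)$ we have the identity
$$
r^{-\eps}(t_r-t)=\frac{(\ell(t)/r)^\eps-1}{10\eps}.
$$
It has three consequences. Only scales $r\ge e^{-10n_1}\ell(t)$ contribute at time $t$. For $r\ge e^{11n_1}\ell(t)$ the inner integral may be taken over all of $\R$. Finally, $(\ell/r)^{1/4}\le e^{3(s'-s)_+}$ on the domain of integration.

The Schwartz bounds now give
$$
\|\nabla B^0\|_{(0)}\le C(\eta,\delta)\,\eps,\qquad\|\nabla B^0\|_{(j)}+\|\omega^{-1}\partial_t\nabla B^0\|_{(j)}\le C(\eta,\delta,\eps,j).
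$$
We set $K_0:=C(\eta,\delta)+1$. Replace the integrand by its value at $x=0$ for $r\ge\jx$, and by zero for $r<\jx$. This changes $B^0$ and $\cO B^0$ by at most $C(\eta,\delta)\eps\omega$. Since $\int_{\jx}^1\eps r^{-\eps-1}\,dr=\omega-1$, we get from \eqref{resp}
\begin{equation}\label{B0}
|\cO B^0-(\omega-1)A|\le(C\eta\delta+o(1))\omega\ \text{ in }Q_T,\qquad|B^0-(\omega-1)\bar B|\le(C\eta\delta+o(1))\omega\ \text{ at }t=0 .
\end{equation}

Let $W^0:=\nabla(B^0+B_*)$. We claim that
\begin{equation}\label{LW}
\|\cL W^0\|^*_{(0)}\le\eps\big(C\eta\delta+C\delta^{3/2}+o(1)\big).
\end{equation}
The part $\nabla B_*$ gives the term $C\eps\delta^{3/2}$ by direct differentiation. For a gradient $W$ we have
$$
\cL W=\cQ\big[D_tW+(\nabla v)^TW-(\cM[\nabla v,B]+c_1)W\big].
$$
For $W=\nabla B^0$ the bracket has the form $\int_0^1\eps r^{-1-2\eps}H_r(t,x/r)\,dr/r$. Since $\gamma+2\eps<\frac15$, Minkowski's inequality bounds the norm $\|\cdot\|^*_{(0)}$ of such an integral by
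$$
C\eps\,\sup_{r,t}\big\|(1+|y|+\ell/r)^{\frac14}H_r(t,y)\big\|_{L^q_y}.
$$

Consider first the scales with $r^\eps\le\delta$. One part of $H_r$ is $\int\nabla R_{s'}\,ds'$, which contributes $C\eta\delta$ by \eqref{res}. The rest consists of bounded Schwartz functions multiplied by the differences between the rescaled coefficients and $h_r$. By \eqref{osc} these differences are $o(1)$ on compact subsets of $\{y\ne0\}$, and by \eqref{close} they are $O(1+|y|^{-\eps})$ everywhere. The transport term is of the same type, because $v(x)=\int_0^1\nabla v(\vartheta x)x\,d\vartheta$. So this part is $o(1)$.

It remains to consider the scales with $r^\eps>\delta$, the periodic images and the term with $c_1$. Their contribution tends to zero as $T\to0$, because of the factor $(\omega+1/T)^{-1}$. This proves \eqref{LW}.

\medskip
\noindent\underline{Step 3: the new stress.} Put $f_k:=\cF_G(B)\nabla\partial_kw$ and
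$$
W:=W^0+\cG(f-\cL W^0),\qquad\text{so that}\quad\cL W=f .
$$
Define $\hat B$ by $\nabla\hat B=\cQ W$, with the mean prescribed in Step~1. By \eqref{X3}, all norms $\|f\|^*_{(j)}$, $j\le m$, tend to zero with $T$. Proposition~\ref{inverse} and \eqref{LW} give
$$
\|\nabla(\hat B-B^0)\|_{(0)}\le\eps\big(C\eta\delta+C\delta^{3/2}+o(1)\big).
$$
This yields the first bound in \eqref{X1} for $\hat B$.

Combine it with \eqref{B0} and Lemma~\ref{weights}\,(b), where the factors $\eps$ and $\eps^{-1}$ cancel. Both errors in \eqref{X2} are then at most
$$
\big(C\eta\delta+C\delta^{3/2}+o(1)\big)\,\omega .
$$
Here $C$ does not depend on $\eta$ or $\delta$. So this is at most $\delta\omega$ if $\eta$, $\delta$, $\eps$ and $T$ are small, in this order. At $t=0$, both $B^0$ and the output of $\cG$ take values in $\cV$. Hence $P\hat BP=B_*$ there, and \eqref{X2} holds for $\hat B$.

For $1\le j\le m$, the Leibniz rule gives $\|\cL W^0\|^*_{(j)}\le C_j(1+L_j)$. By Proposition~\ref{inverse} and \eqref{Lj},
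$$
\|\nabla\hat B\|_{(j)}\le C(\eps,K_0,\dots,K_{j-1})\,(1+K_j)^{3/q}.
$$
Since $q>3$, we can choose $K_1,\dots,K_m$ successively so that the right-hand side is at most $K_j$. The last bound in \eqref{X1} then follows from \eqref{proj}, with $K_{m+1}$ independent of $T$.

We also take the $K_j$ so large that $\cX$ contains $(B^0+B_*+\mathrm{const},0)$, where $B^0$ is built from the constant history. Thus $\cX$ is not empty.

\medskip
\noindent\underline{Step 4: the inertial correction.} Let $\hat w$ solve
$$
\mathrm{Re}\,\partial_t\hat w-\Delta\hat w=\mathsf f:=-\mathrm{Re}\,\big(\cS\partial_t\tilde B+\cP(v\cdot\nabla v)\big),\qquad\hat w(0)=0 .
$$
The field $\nabla\mathsf f$ is obtained by singular integrals from $\partial_t\tilde B$ and $\nabla(v\cdot\nabla v)$. We have $|v|\le C\omega\jx$. By \eqref{X1} and \eqref{X3}, these two fields and their derivatives $\jx^j\nabla^j$, $j\le m$, have $L^q$ norm $O(r^{3/q-2\eps})$ on the shell $\jx\sim r$. Summing over the shells and using Lemma~\ref{weights}\,(a), we get
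$$
\sup_t\sum_{j\le m}\|\jx^j\nabla^{j+1}\mathsf f\|_q\le C(\eps,K_0,\dots,K_{m+1}).
$$

In the norm $\sum_{j\le m}\|\jx^j\nabla^j\cdot\|_q$, the operator $\nabla e^{s\Delta}$ is bounded by $Cs^{-1/2}$. Indeed, when the weight is commuted with the heat kernel, each factor $x-y$ is compensated by moving one derivative onto the kernel. The weight $\jx$ decreases in time, so Duhamel's formula gives
$$
\sum_{j\le m}\|\nabla^2\hat w\|_{(j)}\le C(\eps,K_0,\dots,K_{m+1})\,T^{1/2}.
$$
The equation then bounds $\|\partial_t\hat w\|_q$ independently of $T$. Hence $\hat w$ satisfies \eqref{X3} for small $T$.

\medskip
\noindent\underline{Step 5: the fixed point.} The map $(\tilde B,w)\mapsto(\hat B,\hat w)$ sends $\cX$ into itself, and we check that it is continuous. Along a convergent sequence in $\cX$, interpolation shows that $\nabla v$, $B$ and the flow maps converge locally uniformly in $t<T$. The histories $h_r$ converge pointwise, so $W^0$ and $\cL W^0$ converge in $L^q$ at each time. By dominated convergence, the same holds for every term in the construction of $\cG$ and for $\hat w$. The sums over $(i,l)$ and the Neumann series converge uniformly along the sequence. Since $\cX$ is compact, the images converge in $\cX$.

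By the Schauder--Tychonoff theorem there is a fixed point. At it, $\nabla v=\cO\tilde B+\nabla w$, and \eqref{proj} states that $V=\nabla\tilde B$ solves
$$
\partial_tV+\nabla(v\cdot V)=\cQ\big((\cF_B(\nabla v,B)+c_1)V+\cF_G(B)\nabla(\nabla v)\big).
$$
Differentiating \eqref{gie}, we see that $\nabla B$ solves the same linear equation with the same initial value. The $L^2$ estimate on each interval $[0,t]$, $t<T$, gives $\nabla B=\nabla\tilde B$. Hence $\cS\tilde B=\cS B$, and the equation of Step~4 is \eqref{mom} for $v=\cS B+w$.

Thus $(v,B)$ solves \eqref{mom}--\eqref{gie}. On every interval $[0,t]$ with $t<T$ it is bounded in $W^{m+2,q}\times W^{m+1,q}$. As $q>3$, this gives the regularity stated in the theorem, including at $t=0$. The tensor $B$ is positive definite because $B(0)$ is.

The pointwise bounds follow from \eqref{close}, since $\omega^{-1}$ is comparable with $|x|^\eps+\eps(T-t)$. They show that $v$ is bounded and that the right-hand side of \eqref{temp} belongs to $L^\infty(0,T;L^2(\Omega))$. The temperature obtained in Section~\ref{thermo} is therefore bounded as well. The proof of Theorem~\ref{THM2} is complete. \qed

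\begin{thebibliography}{99}
\bibitem{BLLM} M. Bul\'{\i}\v{c}ek, T. Los, Y. Lu, J. M\'alek, On planar flows of viscoelastic fluids of Giesekus type, Nonlinearity 35 (2022).
\bibitem{BLM} M. Bul\'{\i}\v{c}ek, T. Los, J. M\'alek, On three-dimensional flows of viscoelastic fluids of Giesekus type, Nonlinearity 38 (2025).
\bibitem{BLW} M. Bul\'{\i}\v{c}ek, T. Los, J. Wo\'znicki, On three-dimensional flows of thermo-viscoelastic fluids of Giesekus type, arXiv:2604.27978.
\bibitem{Ca} A. P. Calder\'on, Commutators of singular integral operators, Proc. Nat. Acad. Sci. USA 53 (1965).
\bibitem{CM} J.-Y. Chemin, N. Masmoudi, About lifespan of regular solutions of equations related to viscoelastic fluids, SIAM J. Math. Anal. 33 (2001).
\bibitem{CRW} R. Coifman, R. Rochberg, G. Weiss, Factorization theorems for Hardy spaces in several variables, Ann. of Math. 103 (1976).
\bibitem{Co} W. A. Coppel, Dichotomies in Stability Theory, Lecture Notes in Math. 629, Springer, 1978.
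\bibitem{CMa} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
\bibitem{CMZ} D. C\'ordoba, L. Mart\'{\i}nez-Zoroa, F. Zheng, Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\R^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$, Ann. PDE 11 (2025).
\bibitem{Da} M. Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.
\bibitem{El} T. M. Elgindi, Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\R^3$, Ann. of Math. 194 (2021).
\bibitem{Gi} H. Giesekus, A simple constitutive equation for polymer fluids based on the concept of deformation-dependent tensorial mobility, J. Non-Newtonian Fluid Mech. 11 (1982).
\bibitem{GS} C. Guillop\'e, J.-C. Saut, Existence results for the flow of viscoelastic fluids with a differential constitutive law, Nonlinear Anal. 15 (1990).
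\bibitem{LPL} R. R. Lagnado, N. Phan-Thien, L. G. Leal, The stability of two-dimensional linear flows of an Oldroyd-type fluid, J. Non-Newtonian Fluid Mech. 18 (1985).
\bibitem{LMZ} Z. Lei, N. Masmoudi, Y. Zhou, Remarks on the blowup criteria for Oldroyd models, J. Differential Equations 248 (2010).
\bibitem{Ma} N. Masmoudi, Global existence of weak solutions to macroscopic models of polymeric flows, J. Math. Pures Appl. 96 (2011).
\bibitem{OA} OpenAI, Finite time blowup for the Euler equation, preprint, 2026; exposition by F. Zheng, arXiv:2610.02509.
\bibitem{OA2} OpenAI, Finite time blowup for Navier--Stokes, preprint, 2026; see also Z. Lei, X. Ren, arXiv:2611.41379.
\bibitem{Re} M. Renardy, Global existence of solutions for shear flow of certain viscoelastic fluids, J. Math. Fluid Mech. 11 (2009).
\bibitem{Ru} W. Rudin, Functional Analysis, 2nd ed., McGraw-Hill, 1991, Chapter 9.
\bibitem{St} E. M. Stein, Singular Integrals and Differentiability Properties of Functions, Princeton University Press, 1970, Chapter IV.
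\bibitem{Zh} F. Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.
\end{thebibliography}
\end{document}
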